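\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{main}{Critical KAM Theorem}
\newtheorem*{conv}{Converse Theorem}
\newtheorem*{denj}{Local Denjoy Theorem}
\newtheorem*{step}{Step Lemma}
\newtheorem*{iter}{Iterative Lemma}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{KAM at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a linear flow on the $n$-torus with diophantine exponent $\tau$, we prove
that KAM theory with a modifying term applies to all perturbations which are
small in the Besov space $B^{\tau+1}_{p,2}$ for some $p>1$, or in
$B^{\tau+1}_{1,1}$. The conjugacy is a Sobolev homeomorphism in the first case
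and a $C^1$-diffeomorphism in the second. For $\tau=n-1$ this covers $C^n$,
with no condition on the modulus of continuity, and even $W^{n,p}$. For
$n\ge3$ the result is optimal: it fails in every Besov space not contained in
one of these. A local Denjoy theorem for $C^{d+1}$-diffeomorphisms of the
$d$-torus follows.
\end{abstract}

Let $N=\sum_i\om_i\partial_i$ be a constant vector field on
$\T^n=\R^n/2\pi\Z^n$, $n\ge2$, whose frequencies are diophantine with
exponent $\tau\ge n-1$:
\[
  |\ip{k,\om}|\ge\alpha|k|^{-\tau},\qquad 0\ne k\in\Z^n .
\]
We say that \emph{KAM applies} to a continuous perturbation $P$ if there are a
constant vector $Y$ and a homeomorphism $\Psi$ of the torus, homotopic to the
identity, such that the integral curves of $N+P-Y$ are exactly the curves
$t\mapsto\Psi(\theta+t\om)$. We say that \emph{KAM holds} in a normed space of
vector fields if it applies to all sufficiently small elements.

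Our aim is to find all Besov spaces in which KAM holds. To define them, fix a
smooth even function $\varphi$ on $\R^n$ which equals $1$ for $|\xi|\le1$ and
$0$ for $|\xi|\ge2$. For $P=\sum p_ke_k$, where $e_k=e^{i\ip{k,x}}$, put
\[
  S_KP=\sum_k\varphi(k/K)\,p_ke_k,\qquad
  \Delta_0=S_1,\qquad \Delta_j=S_{2^j}-S_{2^{j-1}} .
\]
For $1\le p,q\le\infty$ the norm of $B^s_{p,q}$ is
\[
  \|P\|_{s,p,q}=\bigl\|\bigl(2^{js}\|\Delta_jP\|_{L^p}\bigr)_{j\ge0}\bigr\|_{\ell^q}.
\]
These spaces grow as $p$ decreases and as $q$ increases. In this notation, the
theorem of P\"oschel~\cite{Po} says that KAM holds in $B^{\tau+1}_{2,1}$, with
a conjugacy of class $C^1$. Both lower indices can be improved.

\begin{main}
Let $\om$ be diophantine with exponent $\tau$.
\begin{itemize}
\item[(a)] KAM holds in $B^{\tau+1}_{p,2}$ for every $p>1$. The maps $\Psi$
and $\Psi^{-1}$ belong to $W^{1,s}$ for all $s<\infty$, so they are H\"older
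continuous with every exponent less than one.
\item[(b)] KAM holds in $B^{\tau+1}_{1,1}$, and here $\Psi$ is a
$C^1$-diffeomorphism.
\end{itemize}
\end{main}

From dimension three on, this is as far as one can go.

\begin{conv}
Let $n\ge3$. The following holds for every $\om$ with exponent $\tau=n-1$, and
for each $\tau>n-1$ it holds for some $\om$ with exponent $\tau$. If
$p=\infty$ and $q>2$, or if $p=1$ and $q>1$, then there are divergence free
$C^\infty$-perturbations, arbitrarily small in $B^{\tau+1}_{p,q}$, to which
KAM does not apply.
\end{conv}

By the elementary inclusions between Besov spaces, the two theorems leave no
case open. For $n\ge3$, KAM holds in $B^s_{p,q}$ for all $\om$ with exponent
$\tau$ if and only if
\[
  s>\tau+1,\qquad\text{or}\qquad s=\tau+1,\ q=1,\qquad\text{or}\qquad
  s=\tau+1,\ p>1,\ q\le2 .
\]

Part (b) gives the conclusion of \cite{Po} under a strictly weaker hypothesis.
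Part (a) with $p=2$ concerns the Sobolev space $H^{\tau+1}$, which is the
limiting case $b=\infty$ of the norms in \cite{Po} and is not covered there.
For $\tau=n-1$ we have
\[
  C^n\subset C^{n-1,1}\subset H^n\subset W^{n,p}\subset B^n_{p,2},
  \qquad 1<p\le2,
\]
and none of these spaces lies in $B^n_{2,1}$. For $n\ge3$ even the case of
$C^n$ appears to be new. The earlier results known to us all require
summability over dyadic scales, either through the norm of \cite{Po}, which is
studied further in \cite{TL}, or through a Dini condition on the derivatives
of order $n$, as in the work of Paulusch~\cite{Pa}.

Much more is known for circle maps with rotation number of constant type,
which correspond to $n=2$, $\tau=1$. Herman~\cite{He} developed their local
theory in Sobolev and Besov spaces. Katznelson and Ornstein~\cite{KO} showed
that the conjugacy of such a map of class $C^2$ is absolutely continuous. Li
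and Wang~\cite{LW} showed that it lies in every $W^{1,s}$, that it is $C^1$ if
the map is also in $B^2_{2,1}$, and that in general it is not Lipschitz, even
near the rotation. So one cannot ask for a diffeomorphism in~(a). On the other
hand, Denjoy's theorem extends to the Zygmund class $B^2_{\infty,\infty}$
\cite{HS}, in contrast to what the Converse Theorem says about higher
dimensions.

In class $C^n$ the modifying term vanishes as soon as one orbit has the right
rotation vector. For maps this gives the following.

\begin{denj}
Let $\zeta\in\R^d$ be such that $(2\pi,\zeta)$ is diophantine with
exponent~$d$. Let $f(x)=x+\zeta+g(x)$, with $g$ periodic and sufficiently
small in $C^{d+1}$. If $f^j(x)/j\to\zeta$ for one $x\in\R^d$, then $f$ is
topologically conjugate on $\T^d$ to the translation by~$\zeta$.
\end{denj}

The class $C^{d+1}$ is the one suggested by McSwiggen's
$C^{d+1-\ep}$-examples with wandering domains~\cite{Mc}. We make no claim
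about maps far from a translation.

The frame of our proof is that of \cite{Po}: Moser's smoothing and modifying
terms~\cite{Mo}, combined with a linearly convergent iteration as proposed by
R\"ussmann~\cite{R10}. The difference is that our corrections are only square
summable, so the Jacobians of the transformations need not stay bounded. We
show that all their moments do. This suffices, because the small divisor
equation can be solved in $L^\infty$ from data in $L^1$. That square
summability should control distortion in the mean is the idea behind the
martingale argument of \cite{KO} on the circle. The counterexamples, in the
last two sections, are built by successive conjugations in the manner of
Anosov and Katok~\cite{AK}.


\section{Norms}

Throughout, $r=\tau+1\ge n$ and $m=\lfloor r\rfloor+1$. The torus has measure
one, $[f]$ is the mean value of $f$, and $|\cdot|$ is the euclidean norm of
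vectors, matrices and tensors. A trigonometric polynomial has order $K$ if its
frequencies satisfy $|k|\le K$. Unless stated otherwise, diffeomorphisms are
smooth and of the form identity plus periodic, and
$\Psi^*X=(D\Psi)^{-1}X\circ\Psi$. The letter $c$ denotes constants that depend
only on $n$, $\tau$ and $\varphi$.

For $K\ge1$ we measure a smooth function at the length scale $1/K$ by
\[
  J_Kf=\sum_{l=0}^mK^{-l}|D^lf|,\qquad
  \|f\|_K=[J_Kf],\qquad |f|_K=\sup J_Kf .
\]
By Leibniz' rule, $J_K(fg)\le c\,J_Kf\,J_Kg$. We need some standard
inequalities. For trigonometric polynomials of order $2K$, those of Bernstein
and Nikolskii state that
\begin{equation}\label{bern}
  \|Df\|_{L^p}\le cK\|f\|_{L^p},\qquad \sup|f|\le cK^{n/p}\|f\|_{L^p}.
\end{equation}
For arbitrary $f$ we have Jackson's inequality
\begin{equation}\label{jack}
  \|f-S_Kf\|_{L^p}\le cK^{-l}\|D^lf\|_{L^p},\qquad 0\le l\le m .
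\end{equation}
Splitting $f$ into $S_Kf$ and $f-S_Kf$, one obtains from these
\begin{equation}\label{intp}
  \|f\|_K\le c\bigl(\|f\|_{L^1}+K^{-m}\|D^mf\|_{L^1}\bigr).
\end{equation}
As $m>n$, Sobolev's inequality on a cube $U$ of side $2\pi/K$ reads
\begin{equation}\label{sob}
  \sup_U|f|\le cK^n\int_UJ_Kf .
\end{equation}

We measure the nonlinearity of a diffeomorphism $\Psi$ relative to its own
Jacobian, by
\[
  \Gamma_\Psi=(D\Psi)^{-1}D^2\Psi,\qquad \gamma_K(\Psi)=K^{-1}|\Gamma_\Psi|_K .
\]
At each point, $\Gamma_\Psi$ is a symmetric bilinear map. With $M=D\Psi$,
\begin{equation}\label{dM}
  \partial_jM=M\,\Gamma_\Psi(\partial_j,\cdot),\qquad
  \partial_j(M^{-1})=-\Gamma_\Psi(\partial_j,\cdot)\,M^{-1}.
\end{equation}
We call $\Phi=\id+v$ an \emph{$\eta$-step at scale $K$} if $\eta\le1/2$ and
\[
  \sup|D^lv|\le\eta K^{l-1},\qquad 0\le l\le m+2 .
\]

\begin{lem}\label{comp}
An $\eta$-step $\Phi$ at scale $K$ is a diffeomorphism with
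$|(D\Phi)^{\pm1}|_K\le c$. For all smooth $f$ and all diffeomorphisms $\Psi$,
\begin{gather*}
  \|f\circ\Phi\|_K\le c\|f\|_K,\qquad
  \|f\circ\Phi-f\|_{L^1}\le c\eta\|f\|_K,\\
  \gamma_K(\Psi\circ\Phi)\le c\,(\gamma_K(\Psi)+\eta).
\end{gather*}
\end{lem}

\begin{proof}
Since $|Dv|\le1/2$, the maps $\Phi_t=\id+tv$, $0\le t\le1$, are
diffeomorphisms with $\det D\Phi_t\ge2^{-n}$. The chain rule gives the bounds
for $(D\Phi)^{\pm1}$ as well as $J_K(f\circ\Phi)\le c\,(J_Kf)\circ\Phi$.
Moreover,
\[
  |f\circ\Phi-f|\le\eta K^{-1}\int_0^1|Df|\circ\Phi_t\,dt .
\]
Integration over the torus yields the two estimates for $f$. The last one
follows from $|D^2v|_K\le c\eta K$ and the identity
\[
  \Gamma_{\Psi\circ\Phi}
  =(D\Phi)^{-1}\bigl((\Gamma_\Psi\circ\Phi)(D\Phi\,\cdot,D\Phi\,\cdot)+D^2v\bigr).
  \qedhere
\]
\end{proof}

The distortion of an invertible matrix $A$ is measured by
\[
  w(A)=|A|^2+|A^{-1}|^2\ \ge\ w(I)=2n .
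\]
To pull back a vector field we only need a moment of this quantity.

\begin{lem}\label{pull}
Let $M=D\Psi$ and $\gamma=\gamma_K(\Psi)\le1$. Then, pointwise,
\begin{equation}\label{DlM}
  K^{-l}|D^l(M^{\pm1})|\le c\gamma\,|M^{\pm1}|,\qquad 1\le l\le m .
\end{equation}
If the vector field $f$ is a trigonometric polynomial of order $2K$, and
$1/p+1/p'=1$, then
\[
  \|\Psi^*f\|_K\le c_1\|w(M)^m\|_{L^{p'}}\|f\|_{L^p},
\]
where $c_1$ is a constant of type $c$.
\end{lem}

\begin{proof}
Repeated differentiation of \eqref{dM} gives \eqref{DlM}. Writing $w=w(M)$, we
thus have $|D^l\Psi|\le cK^{l-1}w^{1/2}$ for $1\le l\le m$, and
$J_K(M^{-1})\le cw^{1/2}$. By the chain rule,
\[
  J_K(\Psi^*f)\le c\,w^{(m+1)/2}\,(J_Kf)\circ\Psi
  \le c\,w^m(\det M)^{1/p}\,(J_Kf)\circ\Psi ,
\]
because $1/\det M\le w^{n/2}$ and $n+1\le m$. The $L^p$-norm of
$(\det M)^{1/p}(J_Kf)\circ\Psi$ equals that of $J_Kf$, which is at most
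$c\|f\|_{L^p}$ by \eqref{bern}. Now apply H\"older's inequality.
\end{proof}


\section{Small Divisors}

Let $\partial_\om=\sum_i\om_i\partial_i$. For a trigonometric polynomial $f$ put
\[
  Lf=\sum_{k\ne0}\frac{f_k}{i\ip{k,\om}}\,e_k,
  \qquad\text{so that}\qquad \partial_\om Lf=f-[f].
\]
With $L^2$ in place of $L^1$, the next estimate follows from R\"ussmann's
bound for sums of small divisors \cite{R76} and is the one used in \cite{Po}.
To reach $L^1$ we integrate along the flow, as in the usual proof of Bohr's
inequality, and use band limited majorants.

\begin{lem}\label{sd}
For trigonometric polynomials $f$ of order $K\ge1$,
\[
  \sup|Lf|\le c\,\alpha^{-1}K^\tau\|f\|_{L^1}.
\]
\end{lem}

\begin{proof}
We may take $K$ to be an integer. Let $\mathcal F_K\ge0$ be the Fej\'er kernel
on the circle, with coefficients $(1-|j|/K)_+$. Convolution with
$\prod_i(2\mathcal F_{2K}-\mathcal F_K)(x_i)$ reproduces $f$. Hence
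\[
  |f|\le G:=|f|*\prod_i(2\mathcal F_{2K}+\mathcal F_K)(x_i),
\]
where $G$ has order $2nK$ and $[G]=3^n\|f\|_{L^1}$. With
$T=\alpha^{-1}(2nK)^\tau$, every nonzero frequency $k$ of $f$ or $G$ satisfies
$T|\ip{k,\om}|\ge1$.

On the real line write $\hat g(\xi)=\int g(t)e^{it\xi}\,dt$. Take a real, even
Schwartz function $\psi$ with $\hat\psi(0)=1$ and $\hat\psi(\xi)=0$ for
$|\xi|\ge1$, and put
\[
  g(t)=\int_{-\infty}^t\psi(s)\,ds-\mathbf 1_{t>0}.
\]
Then $g$ is odd, $\hat g(\xi)=1/(i\xi)$ for $|\xi|\ge1$, and
$|g(t)|\le c/(1+t^2)$. So $|g|\le h$, where $h$ is a suitable multiple of the
convolution of $1/(1+t^2)$ with $(1-\cos t)/t^2$. This function is integrable,
and $\hat h(\xi)=0$ for $|\xi|\ge1$. Comparing Fourier coefficients we find
$Lf(x)=T\int g(t)f(x+tT\om)\,dt$, and therefore
\[
  |Lf(x)|\le T\int h(t)\,G(x+tT\om)\,dt=T\,\hat h(0)\,[G].
  \qedhere
\]
\end{proof}


\section{Distortion}

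An $\eta$-step changes the distortion at a point by a relative amount of order
$\eta$. The change in the mean is only of second order. This is the reason why
square summability suffices.

\begin{lem}\label{dist}
Let $\gamma=\gamma_K(\Psi)\le1$, and let $\Phi$ be an $\eta$-step at scale
$K$. Put $M=D\Psi$, $M_+=D(\Psi\circ\Phi)$ and $\beta=\eta(\gamma+\eta)$. Then
\begin{equation}\label{dsup}
  \sup w(M_+)\le e^{4\eta}\sup w(M),\qquad \sup|M_+-M|\le c\eta\sup|M|,
\end{equation}
and, for all $s\ge1$,
\begin{align}
  [w(M_+)^s]&\le e^{cs^2\beta}\,[w(M)^s],\label{dmom}\\
  [\,|M_+^{-1}-I|^2]&\le[\,|M^{-1}-I|^2]+c\beta\,[w(M)].\label{dinv}
\end{align}
\end{lem}

\begin{proof}
The estimates \eqref{dsup} follow from $M_+=(M\circ\Phi)(I+Dv)$ and
$|DM|\le cK|M|$.

For the other two let $\Phi_t=\id+tv$, $\Psi_t=\Psi\circ\Phi_t$,
$M_t=D\Psi_t$ and $\Gamma=\Gamma_{\Psi_t}$, where $0\le t\le1$. Then
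$\partial_t\Psi_t=M_tu$ with $u=(D\Phi_t)^{-1}v$, and so
\[
  \partial_tM_t=M_t\bigl(Du+\Gamma(u,\cdot)\bigr).
\]
We have $|u|\le2\eta/K$, and $|\Gamma|\le cK(\gamma+\eta)$ by
Lemma~\ref{comp}. Thus $|\Gamma||u|\le c\beta$.

For a smooth function $F$ of invertible matrices put
\[
  \nabla_{ij}F(A)=\frac d{dh}\Big|_{h=0}F(A+hAI_{ij}),
\]
where the $I_{ij}$ are the matrix units. Then
\[
  \frac d{dt}[F(M_t)]
  =\sum_{i,j}\bigl[\nabla_{ij}F(M_t)\,\bigl(\partial_ju_i+\Gamma(u,\cdot)_{ij}\bigr)\bigr].
\]
We integrate the terms with $\partial_ju_i$ by parts. By \eqref{dM},
\[
  \partial_j\bigl(\nabla_{ij}F(M_t)\bigr)
  =\sum_{k,l}(\nabla_{kl}\nabla_{ij}F)(M_t)\,\Gamma(\partial_j,\cdot)_{kl}.
\]
Now every term contains both $\Gamma$ and $u$, and we obtain
\[
  \Bigl|\frac d{dt}[F(M_t)]\Bigr|
  \le c\beta\,\bigl[(|\nabla F|+|\nabla^2F|)(M_t)\bigr].
\]
Since $\nabla_{ij}A=AI_{ij}$ and $\nabla_{ij}(A^{-1})=-I_{ij}A^{-1}$, we have
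$|\nabla F|+|\nabla^2F|\le cs^2F$ for $F=w^s$. Gronwall's inequality gives
\eqref{dmom}, and also $[w(M_t)]\le c[w(M)]$. For $F=|A^{-1}-I|^2$ we have
$|\nabla F|+|\nabla^2F|\le cw$, and \eqref{dinv} follows.
\end{proof}


\section{Outline and Step Lemma}

At each stage of the iteration we have a truncation $P'$ of $P$, a constant
$Y$ and a diffeomorphism $\Psi$ with $\Psi^*(N+P'-Y)=N+Q$. The error $Q$ is
measured at some scale $K$, in units of $K^{-r}$. One step adjusts $Y$ and
$\Psi$ so that the error, measured in the same way at the scale $bK$, is
halved. After that the next block of $P$ is added, with the help of
Lemma~\ref{pull}. It is essential that the step needs no uniform bound on
$D\Psi$.

\begin{step}
There are a power $b\ge2$ of two and constants $\ep_*,C_*>0$, depending only
on $n$, $\tau$, $\varphi$ and $\alpha$, with the following property. Suppose
that $K\ge1$, $M=D\Psi$, and
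\[
  \gamma=\gamma_K(\Psi)\le1,\qquad [\,|M^{-1}-I|^2]\le\frac14,\qquad
  \ep=K^r\|Q\|_K\le\ep_* .
\]
Then there are a constant vector $Z$ with $|Z|\le2\ep K^{-r}$ and an
$\eta$-step $\Phi$ at scale $K$ with $\eta=C_*\ep$, such that
$\Phi^*(N+Q-\Psi^*Z)=N+Q^+$ and
\[
  (bK)^r\|Q^+\|_{bK}\le\frac\ep2,\qquad
  \gamma_{bK}(\Psi\circ\Phi)\le\frac{\gamma+\eta}2 .
\]
\end{step}

\begin{proof}
We fix $b$ at the end. The constants $c$ do not depend on it.

As $|[M^{-1}]-I|\le1/2$, the vector $Z=[M^{-1}]^{-1}[Q]$ is well defined, and
$|Z|\le2\|Q\|_K$. By \eqref{DlM} we have $\|M^{-1}\|_K\le c$. So
$R=Q-\Psi^*Z=Q-M^{-1}Z$ satisfies
\[
  [R]=0,\qquad \|R\|_K\le c\|Q\|_K .
\]
Let $v=LS_{bK}R$ and $\Phi=\id+v$. Lemma~\ref{sd} and \eqref{bern} give
\[
  \sup|D^lv|\le c\alpha^{-1}(bK)^{\tau+l}\,\ep K^{-r}\le C_*\ep K^{l-1},
  \qquad 0\le l\le m+2,
\]
with $C_*=c\alpha^{-1}b^{\tau+m+2}$. So $\Phi$ is an $\eta$-step at scale $K$,
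provided $C_*\ep_*\le1/2$.

Since $\partial_\om v=S_{bK}R$, the new error is
\[
  Q^+=(D\Phi)^{-1}(R\circ\Phi-S_{bK}R).
\]
From Lemma~\ref{comp} and \eqref{jack} we get $\|Q^+\|_K\le c\|Q\|_K$, hence
\[
  (bK)^{-m}\|D^mQ^+\|_{L^1}\le cb^{-m}\|Q\|_K .
\]
They also give
\[
  \|Q^+\|_{L^1}\le2\|R\circ\Phi-R\|_{L^1}+2\|R-S_{bK}R\|_{L^1}
  \le c(\eta+b^{-m})\|Q\|_K .
\]
By \eqref{intp} at the scale $bK$, and by Lemma~\ref{comp} once more,
\[
  (bK)^r\|Q^+\|_{bK}\le c\,(b^r\eta+b^{r-m})\,\ep,\qquad
  \gamma_{bK}(\Psi\circ\Phi)\le\frac{\gamma_K(\Psi\circ\Phi)}b
  \le\frac cb(\gamma+\eta).
\]
As $m>r$, we can choose $b$ with $cb^{r-m}\le1/4$ and $c/b\le1/2$. Then we
choose $\ep_*$ so small that also $cb^rC_*\ep_*\le1/4$.
\end{proof}


\section{Iteration}

We treat both parts of the theorem together. In case (a) we have $p>1$ and
$q=2$, in case (b) we have $p=q=1$. Constants $C$ may now also depend on
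$\alpha$ and $p$. Put $P_{-1}=0$ and, for $\nu\ge0$,
\[
  K_\nu=b^\nu,\qquad P_\nu=S_{K_\nu}P,\qquad
  \rho_\nu=K_\nu^r\|P_\nu-P_{\nu-1}\|_{L^p}.
\]
Each difference consists of at most $\log_2b$ dyadic blocks, so
\[
  \delta:=\|(\rho_\nu)\|_{\ell^q}\le C\|P\|_{r,p,q}.
\]

\begin{iter}
If $\delta$ is small enough, there are constants $Y_\nu$ and diffeomorphisms
$\Psi_\nu$, starting with $Y_0=0$ and $\Psi_0=\id$, such that
\[
  \Psi_\nu^*(N+P_\nu-Y_\nu)=N+Q_\nu
\]
and the following holds. The sequences
\[
  \ep_\nu=K_\nu^r\|Q_\nu\|_{K_\nu},\qquad \eta_\nu=C_*\ep_\nu,\qquad
  \gamma_\nu=\gamma_{K_\nu}(\Psi_\nu)
\]
have $\ell^q$-norm at most $C\delta$. We have
$|Y_{\nu+1}-Y_\nu|\le2\ep_\nu K_\nu^{-r}$ and
$\Psi_{\nu+1}=\Psi_\nu\circ\Phi_\nu$, where $\Phi_\nu$ is an $\eta_\nu$-step
at scale $K_\nu$. Finally, $M_\nu=D\Psi_\nu$ satisfies
\begin{equation}\label{mom}
  [w(M_\nu)^s]\le(2n)^se^{Cs^2\delta^2}\quad(s\ge1),\qquad
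  [\,|M_\nu^{-1}-I|^2]\le C\delta^2 .
\end{equation}
\end{iter}

\begin{proof}
Let $B=c_1(4n)^m$, $\ep_{-1}=0$ and $Q^+_{-1}=0$. Suppose that the Step Lemma
has been applied to $\Psi_\mu$, $Q_\mu$, $K_\mu$ for all $\mu<\nu$, with
$Y_{\mu+1}=Y_\mu+Z_\mu$, and that
\begin{equation}\label{rec}
  \ep_\mu\le\tfrac12\ep_{\mu-1}+B\rho_\mu
\end{equation}
for these $\mu$. For $\nu=0$ this assumption is empty.

By \eqref{rec}, the $\ell^q$-norm of $(\ep_\mu)_{\mu<\nu}$ is at most
$2B\delta$. Since $\gamma_0=0$ and
$\gamma_{\mu+1}\le(\gamma_\mu+\eta_\mu)/2$, those of $(\eta_\mu)_{\mu<\nu}$
and $(\gamma_\mu)_{\mu\le\nu}$ are at most $2BC_*\delta$. Because $q\le2$,
\[
  \sum_{\mu<\nu}\eta_\mu(\gamma_\mu+\eta_\mu)\le8B^2C_*^2\delta^2 .
\]
So \eqref{dmom} and \eqref{dinv} give \eqref{mom}, with $C$ independent of
$\nu$. If $\delta$ is small, independently of $\nu$, it follows that
$\gamma_\nu\le1$ and
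\[
  \|w(M_\nu)^m\|_{L^{p'}}\le(4n)^m .
\]
In case (a) we use \eqref{mom} with $s=mp'<\infty$ for this. In case (b) we
use \eqref{dsup} and $\sum\eta_\mu\le C\delta$.

The error at stage $\nu$ is
\[
  Q_\nu=Q_{\nu-1}^++\Psi_\nu^*(P_\nu-P_{\nu-1}).
\]
The Step Lemma bounds the first term and Lemma~\ref{pull} the second, and this
gives \eqref{rec} for $\mu=\nu$. In particular $\ep_\nu\le2B\delta$. For small
$\delta$ all hypotheses of the Step Lemma therefore hold at stage $\nu$, and
the induction continues.
\end{proof}


\section{Convergence}

The $Y_\nu$ converge to some $Y$, with $|Y-Y_\nu|\le C\delta K_\nu^{-r}$. By
\eqref{dsup} and the Cauchy--Schwarz inequality,
\begin{equation}\label{grow}
  \sup w(M_\nu)\le2n\,e^{C\delta\sqrt\nu}\ \ \text{in case (a)},\qquad
  \sup w(M_\nu)\le C\ \ \text{in case (b)}.
\end{equation}
We also have
\[
  \sup|\Psi_{\nu+1}-\Psi_\nu|\le K_\nu^{-1}\sup|M_\nu|,\qquad
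  \sup|\Psi_{\nu+1}^{-1}-\Psi_\nu^{-1}|=\sup|\Phi_\nu^{-1}-\id|\le K_\nu^{-1}.
\]
Hence $\Psi_\nu$ and $\Psi_\nu^{-1}$ converge uniformly, necessarily to a
homeomorphism $\Psi$ and its inverse. By \eqref{mom}, both $[\,|M_\nu|^s]$ and
\[
  [\,|D(\Psi_\nu^{-1})|^s]=[\,|M_\nu^{-1}|^s\det M_\nu]\le[w(M_\nu)^{(s+n)/2}]
\]
are bounded in $\nu$ for each $s<\infty$. So $\Psi$ and $\Psi^{-1}$ lie in
$W^{1,s}$. In case (b), \eqref{dsup} and \eqref{grow} show that $M_\nu$
converges uniformly to an invertible limit, so $\Psi$ is a
$C^1$-diffeomorphism.

It remains to identify the integral curves. This needs an argument, since $P$
need not be Lipschitz. We have $\Psi_\nu^*(N+P-Y)=N+E_\nu$ with
\begin{equation}\label{Enu}
  E_\nu=Q_\nu+M_\nu^{-1}\bigl((P-P_\nu)\circ\Psi_\nu+Y_\nu-Y\bigr).
\end{equation}
By \eqref{sob}, $\sup|Q_\nu|\le cK_\nu^{n-r}\ep_\nu\to0$. By \eqref{bern},
\[
  \sup|P-P_\nu|\le c\sum_{\mu>\nu}K_\mu^{n/p-r}\rho_\mu .
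\]
This tends to zero, so $P$ is continuous. In case (a) it does so
geometrically, as $n/p<r$. In view of \eqref{grow}, $E_\nu\to0$ uniformly in
both cases. Now let $x(t)$ be any integral curve of $N+P-Y$. Then
\[
  |\Psi_\nu^{-1}(x(t))-\Psi_\nu^{-1}(x(0))-t\om|\le|t|\sup|E_\nu|\to0,
\]
so $x(t)=\Psi(\theta+t\om)$ with $\theta=\Psi^{-1}(x(0))$. By Peano's theorem
an integral curve passes through every point. The Critical KAM Theorem is
proved.


\section{Rotation Vectors}

\begin{lem}\label{rot}
Let $r$ be an integer, and let $P$ be sufficiently small in $C^r$. If $N+P$
has an integral curve with $x(t)/t\to\om$ as $t\to\infty$, then the modifying
term constructed above, with $p=q=2$, vanishes.
\end{lem}

\begin{proof}
Let $\delta'=\|P\|_{C^r}$, so that $\delta\le C\delta'$. We show by induction
that $K_\nu^r|Y|\le1$ for all $\nu$. This is clear for $\nu=0$. Assume it for
some $\nu$, and write $K=K_\nu$, $M=M_\nu$.

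The curve $\theta(t)=\Psi_\nu^{-1}(x(t))$ is an integral curve of $N+E$, where
$E=E_\nu+M^{-1}Y$, and $\theta(t)/t\to\om$. Let the probability measure
$\lambda$ be a weak limit of time averages along it. Then, for all smooth $g$,
\[
  \int E\,d\lambda=0,\qquad \int Dg\,(\om+E)\,d\lambda=0 .
\]
Put $a=K^r\int|E-Y|\,d\lambda$. The first identity gives $K^r|Y|\le a$, hence
$K^r\int|E|\,d\lambda\le2a$. In the second we take $g=Lf$, with $f$ of order
$nK$. By Lemma~\ref{sd} and \eqref{bern},
\[
  \Bigl|\int f\,d\lambda-[f]\Bigr|\le\sup|Dg|\int|E|\,d\lambda\le Ca\|f\|_{L^1}.
\]
The kernel $\prod_i\mathcal F_K(x_i)$ is at least $(4K/\pi^2)^n$ on
$[-\pi/K,\pi/K]^n$. Taking its translates for $f$, we see that every cube of
side $2\pi/K$ has $\lambda$-measure at most $C(1+a)K^{-n}$. We tile the torus
by such cubes and use \eqref{sob} to get
\[
  \int|f|\,d\lambda\le C(1+a)\|f\|_K\qquad\text{for all smooth }f .
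\]

By \eqref{Enu}, \eqref{jack} and the induction hypothesis,
\[
  K^r|E-Y|\le K^r|Q_\nu|+C\delta'|M^{-1}|+|M^{-1}-I| .
\]
Here $K^r\|Q_\nu\|_K\le C\delta'$, and $\|M^{-1}-I\|_K\le C\delta'$ by
\eqref{mom} and \eqref{DlM}. Hence $a\le C\delta'(1+a)$. For small $\delta'$
this implies $K^r|Y|\le a\le b^{-r}$, which is the claim for $\nu+1$.
\end{proof}

The Local Denjoy Theorem follows by suspension. Let $n=r=d+1$ and
$\om=(2\pi,\zeta)$. Take a smooth function $\chi$ on $[0,1]$ which equals $0$
near $0$ and $1$ near~$1$, and put
\[
  f_t=\id+t\zeta+\chi(t)g,\qquad
  P(2\pi t,y)=\bigl(0,\ \chi'(t)\,g(f_t^{-1}(y))\bigr),\qquad 0\le t\le1 .
\]
Then $P$ is small in $C^n(\T^n)$, and $f$ is the time one map of $N+P$ on the
section $\{0\}\times\T^d$. By Lemma~\ref{rot}, $\Psi$ conjugates $N$ to $N+P$.
The first component of $\Psi-\id$ is invariant under the linear flow, hence
constant, and after composing $\Psi$ with a translation it is zero. Then
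$\Psi$ preserves the section and conjugates the translation by $\zeta$ to $f$.


\section{Resonances}

From now on $n\ge3$. The counterexamples require pairs of independent near
resonances of comparable order.

\begin{lem}\label{res}
Every $\om$ with exponent $\tau=n-1$, and for each $\tau>n-1$ some $\om$ with
exponent $\tau$, has the following property. Along some sequence $K\to\infty$
there are $k_1,k_2\in\Z^n$, depending on $K$, such that
\[
  k_i/K\to\kappa_i,\qquad K^\tau\ip{k_i,\om}\to\sigma_i\ne0,\qquad i=1,2,
\]
with linearly independent vectors $\kappa_1,\kappa_2$.
\end{lem}

\begin{proof}
For $u\ge0$ let $\ell_1(u)\le\dots\le\ell_n(u)$ be the logarithms of the
successive minima, with respect to $\Z^n$, of the convex body
$\{|\xi|\le1,\ |\ip{\xi,\om}|\le e^{-u}\}$. Thus $e^{\ell_1(u)}$ is the least
value of $\max(|k|,e^u|\ip{k,\om}|)$ for $k\ne0$, and $\om$ has exponent
$\tau$ if and only if $\ell_1(u)\ge u/r-O(1)$. We first arrange that, in
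addition,
\begin{equation}\label{l2}
  \ell_2(u)\le u/r+O(1)\quad\text{along a sequence }u\to\infty .
\end{equation}
For $r=n$ this is automatic, since $\sum_i\ell_i(u)=u+O(1)$ by Minkowski's
second theorem.

For $r>n$ we use a theorem of Roy \cite[Theorem 4.2 and Corollary 4.7]{Ro}. It
concerns continuous, piecewise linear maps $\Lambda\colon[1,\infty)\to\R^n$
with three properties:
\begin{itemize}
\item[(i)] $0\le\Lambda_1\le\dots\le\Lambda_n$ and $\sum_i\Lambda_i(u)=u$;
\item[(ii)] on each linear piece the components in one block of consecutive
indices coincide and increase, while the others are constant;
\item[(iii)] if at a break point the block $i,\dots,i'$ is followed by the
block $j,\dots,j'$ and $i<j'$, then $\Lambda_i=\dots=\Lambda_{j'}$ at that
point.
\end{itemize}
The theorem states that for every such $\Lambda$ there is an $\om\ne0$ for
which $\ell-\Lambda$ is bounded. We start with equal components, raise the
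block $3,\dots,n$ until $\Lambda_1=\Lambda_2=u/r$, then raise the block $1,2$
until all components are equal again, and repeat. Since $1/2>1/r$, we have
$\Lambda_1\ge u/r$ throughout. So $\om$ has exponent $\tau$ and satisfies
\eqref{l2}.

With $K=e^{u/r}$, \eqref{l2} provides independent $k_1,k_2\in\Z^n$ with
$k_i=O(K)$ and $\ip{k_i,\om}=O(K^{-\tau})$. The limits $\kappa_i$, $\sigma_i$
exist along a subsequence, and the diophantine condition gives
\[
  |x\sigma_1+y\sigma_2|\,|x\kappa_1+y\kappa_2|^\tau\ge\alpha,
  \qquad 0\ne(x,y)\in\Z^2 .
\]
In particular $\sigma_i\ne0$ and $\kappa_i\ne0$. If $\kappa_1$ and $\kappa_2$
were parallel, Dirichlet's theorem would give, for every large $R$, a nonzero
pair $(x,y)=O(R)$ with $x\kappa_1+y\kappa_2=O(1/R)$. This is impossible, as
$\tau\ge2$.
\end{proof}

We fix such an $\om$. Limits in $K$ are taken along the sequence of the lemma,
and constants $C$ may depend on $\om$, $\kappa_i$ and $\sigma_i$. Define
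$a_1,a_2$ in the span of $k_1,k_2$ by
\[
  \ip{k_1,a_1}=\ip{k_2,a_2}=0,\qquad \ip{k_1,a_2}=\ip{k_2,a_1}=K .
\]
They converge to a basis $\bar a_1,\bar a_2$ of the plane spanned by
$\kappa_1,\kappa_2$, which is dual to $\kappa_2,\kappa_1$. For real $t_1,t_2$
we consider the divergence free waves
\begin{equation}\label{wave}
  G=K^{-r}\sum_{i=1,2}t_i\,a_i\cos\ip{k_i,\theta}.
\end{equation}

We let $A\in SL(2,\R)$ act on the limiting plane in the basis
$\bar a_1,\bar a_2$, and as the identity on its orthogonal complement. Call
the resulting $n\times n$-matrix $\hat A$. The shears
\[
  U_1(g)=\begin{pmatrix}1&g\\0&1\end{pmatrix},\qquad
  U_2(g)=\begin{pmatrix}1&0\\g&1\end{pmatrix}
\]
then become $I+g\,\bar a_i\kappa_i^T$. Let $A^{(i)}$ be the $i$-th column of
$A$. Up to order and sign, the second row of $A^{-1}$ has the entries of
$A^{(1)}$, and the first row those of $A^{(2)}$. So there is a constant $C_0$
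with
\begin{equation}\label{col}
  |\hat A\bar a_i|\le C_0|A^{(i)}|,\qquad |\hat A^{-T}\kappa_i|\le C_0|A^{(i)}| .
\end{equation}
For a volume preserving diffeomorphism $\Psi$ with Jacobian $M$, and for
$\rho>0$, we introduce the open sets
\[
  \Omega_i(\Psi,\rho)=\{\theta:\ |M\bar a_i|<C_0\rho,\ |M^{-T}\kappa_i|<C_0\rho\}.
\]
When the $i$-th wave is pushed forward by $\Psi$, its amplitude and its
frequency are both multiplied by $O(\rho)$ on this set. The next lemma shows
that, up to conjugacy, the wave can be concentrated there.

\begin{lem}\label{move}
Suppose that $\Psi$ preserves volume, and that both sets $\Omega_i(\Psi,\rho)$
have measure greater than $\mu>0$. Fix $t_1,t_2$ and $p\in\{1,\infty\}$. Then
there are volume preserving diffeomorphisms $\Theta$, tending to the identity
in $C^1$ as $K\to\infty$, such that
\[
  W=(\Psi\circ\Theta)_*(N+G)-\Psi_*N
\]
tends to zero uniformly, and
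\[
  \limsup_{K\to\infty}\|W\|_{r,p,1}\le C\,(|t_1|+|t_2|)\,\rho^{r+1}\mu^{1/p-1}.
\]
The constant $C$ does not depend on $\Psi$, $\rho$, $\mu$, $t_1$, $t_2$.
\end{lem}

\begin{proof}
There is a continuous function with support in $\Omega_i$, mean value one, and
values in $[0,1/\mu]$. Its $L^p$-norm is at most $\mu^{1/p-1}$. Approximating
it uniformly, we find a real trigonometric polynomial
$\chi_i=\sum_j\chi_{ij}e_j$, independent of $K$, with $\chi_{i0}=1$ and
\begin{equation}\label{chi}
  \bigl\|\chi_i\,|M\bar a_i|\,|M^{-T}\kappa_i|^l\bigr\|_{L^p}
  \le2(C_0\rho)^{l+1}\mu^{1/p-1},\qquad l=0,m .
\end{equation}
Let $a_{ij}$ be the projection of $a_i$ orthogonal to $k_i+j$. Then
$a_{i0}=a_i$ and $a_{ij}\to\bar a_i$. The vector field
\[
  \tilde G=K^{-r}\sum_it_i\operatorname{Re}\sum_j\chi_{ij}\,a_{ij}\,e_{k_i+j}
\]
is divergence free, and its terms with $j=0$ add up to $G$. The finitely many
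other terms have no small divisors, because
$\ip{k_i+j,\om}\to\ip{j,\om}\ne0$.

Write $f=O_*(K^{-s})$ if $\sup|D^lf|=O(K^{l-s})$ for every $l\ge0$, and define
$o_*$ likewise. The implied constants may depend on all the fixed data. The
vector field $V=L(\tilde G-G)$ is divergence free and $O_*(K^{-r})$. Let
$\Theta_t$ be its flow, and $\Theta=\Theta_1$. In the coordinates $K\theta$,
the field $V$ is $O(K^{1-r})$ in every $C^l$-norm. Hence, for $|t|\le1$,
\[
  \Theta_t-\id=O_*(K^{-r}),\qquad
  (\Theta_t)_*F=F+O_*(K^{1-2r})\quad\text{if }F=O_*(K^{-r}).
\]
In particular $\Theta\to\id$ in $C^1$. Since
$\frac d{dt}(\Theta_t)_*N=(\Theta_t)_*\partial_\om V$ and
$\partial_\om V=\tilde G-G$, we get
\[
  \Theta_*(N+G)=N+\tilde G+O_*(K^{1-2r}).
\]
Consequently,
\[
  W\circ\Psi=K^{-r}\sum_it_i\,\chi_i\,M\bar a_i\cos\ip{k_i,\theta}+o_*(K^{-r}).
\]
As $\Psi$ and $\chi_i$ are fixed, the leading term of $D^lW$ arises when all
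derivatives fall on the cosines. The gradient of the phase
$\ip{k_i,\Psi^{-1}(x)}$ at $x=\Psi(\theta)$ is $M^{-T}k_i$. So, uniformly on
the torus,
\[
  |D^lW|\circ\Psi\le K^{l-r}\Bigl(\sum_i|t_i\chi_i|\,|M\bar a_i|\,
  |M^{-T}\kappa_i|^l+o(1)\Bigr).
\]

Finally, for $\lambda\ge1$ we apply \eqref{jack} with $l=0$ to the blocks
$\Delta_jW$ with $2^j\le\lambda$, and with $l=m$ to the others. This gives
\[
  \|W\|_{r,p,1}\le c\bigl(\lambda^r\|W\|_{L^p}+\lambda^{r-m}\|D^mW\|_{L^p}\bigr).
\]
Take $\lambda=\rho K$. As $\Psi$ preserves volume, the claim follows from
\eqref{chi}.
\end{proof}


\section{Counterexamples}

We now prove the Converse Theorem, where we may assume $q<\infty$. First we
compose a large number of weak shears. This costs almost nothing in
$B^r_{p,q}$, but it lets the Jacobian perform a random walk which makes the
sets $\Omega_i(\Psi,\rho)$ large enough. Then Lemma~\ref{move} allows us to
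insert, again at small cost, a pair of waves which is strong enough to trap
orbits.

\medskip\noindent\emph{A random walk.}
Fix $0<\rho<1$. For a large integer $T$ put
\[
  h=\sqrt{2/T}\quad\text{if }p=\infty,\qquad h=10/T\quad\text{if }p=1 .
\]
By the assumption on $q$, in both cases
\begin{equation}\label{cost}
  Th^q\to0\qquad\text{as }T\to\infty .
\end{equation}
For $l=1,\dots,3T$ let $(i_l,h_l)$ be $(1,h/\rho)$ for the first $T$ indices,
$(2,h)$ for the next $T$, and $(1,h)$ for the last $T$. With independent,
uniformly distributed angles $\vartheta_l$ define
\[
  A_0=I,\qquad A_l=A_{l-1}\,U_{i_l}(h_l\cos\vartheta_l).
\]
Each $A_l$ has the form $U_1(g_1/\rho)\,U_2(g_2)\,U_1(g_3)$, where
$g_1,g_2,g_3$ are independent, and each of them is $h$ times a sum of at most
$T$ of the cosines. For $T\ge50$ they have mean zero and variance at most one.
By Chebyshev's inequality all three are less than $3$ in modulus with
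probability at least $2/3$. So there is a $\rho_1$, depending only on $\rho$,
such that
\begin{equation}\label{prob1}
  \operatorname{Prob}\bigl(|A_l^{(i)}|<\rho_1\bigr)\ge\tfrac23,
  \qquad 0\le l\le3T,\quad i=1,2 .
\end{equation}

The columns of the final matrix $A_{3T}$ are $(x+g_1y/\rho,\ y)$, with
$(x,y)=(1,g_2)$ for the first and $(x,y)=(g_3,1+g_2g_3)$ for the second.
Either column is shorter than $\rho$ if
\[
  1<g_3<2,\qquad \rho/4<y<\rho/2,\qquad |x+g_1y/\rho|<\rho/2 .
\]
For given $g_3$, the second condition describes an interval of $g_2$ in
$(-1,1)$ of length at least $\rho/8$. For given $g_2$ and $g_3$, the third
describes an interval of $g_1$ in $(-10,0)$ of length at least $2\rho$. For
each column we thus obtain an open subset of $(-10,10)^3$ of volume at least
$\rho^2/4$. If $p=\infty$, the law of $(g_1,g_2,g_3)$ tends to the standard
Gaussian as $T\to\infty$. If $p=1$, its support is $[-10,10]^3$. Hence, for
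large $T$,
\begin{equation}\label{prob2}
  \operatorname{Prob}\bigl(|A_{3T}^{(i)}|<\rho\bigr)>\mu,\qquad i=1,2 .
\end{equation}
Here $\mu=c_0\rho^2$ with an absolute constant $c_0>0$ if $p=\infty$, while
for $p=1$ we only need that $\mu$ is some positive number.

\medskip\noindent\emph{Realizing the walk.}
We claim that for each $l\le3T$ there is a sequence of volume preserving
diffeomorphisms $\Psi$ along which the law of $D\Psi$ under Lebesgue measure
converges weakly to that of $\hat A_l$, and
\begin{equation}\label{claim}
  \limsup\|\Psi_*N-N\|_{r,p,q}^q\le l\,(C_\rho h)^q ,
\end{equation}
where $C_\rho$ does not depend on $l$ or $T$.

For $l=0$ take the identity. For $l\ge1$, let $\Psi$ be a member of the
sequence for $l-1$. By \eqref{col}, \eqref{prob1} and weak convergence we may
assume that both sets $\Omega_i(\Psi,\rho_1)$ have measure greater than $1/2$.
Let $i=i_l$, and let $G$ be the single wave \eqref{wave} with
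$t_i=\sigma_ih_l$ and the other coefficient zero. Since $\ip{k_i,a_i}=0$, the
shear
\[
  \Sigma(\theta)=\theta+\frac{t_iK^{-r}}{\ip{k_i,\om}}\,a_i\sin\ip{k_i,\theta}
\]
is a volume preserving diffeomorphism which leaves $\ip{k_i,\theta}$
invariant. Therefore $\Sigma_*N=N+G$. Take $\Theta$ and $W$ from
Lemma~\ref{move}, applied with $\rho_1$ and $1/2$, and put
$\Psi'=\Psi\circ\Theta\circ\Sigma$. Then
\[
  \Psi'_*N=\Psi_*N+W,\qquad \limsup_{K\to\infty}\|W\|_{r,p,q}\le C_\rho h .
\]
Each fixed dyadic block of $W$ tends to zero, and $\Psi_*N-N$ does not depend
on $K$. Splitting the sum over the blocks at a large index, we find
\[
  \limsup_{K\to\infty}\|\Psi'_*N-N\|_{r,p,q}^q
  \le\|\Psi_*N-N\|_{r,p,q}^q+(C_\rho h)^q .
\]
Moreover, $\Sigma\to\id$ uniformly and $\Theta\to\id$ in $C^1$, so that
\[
  D\Psi'(\theta)
  =D\Psi(\theta)\bigl(I+h_l\cos\ip{k_i,\theta}\,\bar a_i\kappa_i^T\bigr)+o(1)
\]
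uniformly. As $|k_i|\to\infty$, the pair $(\theta,\ip{k_i,\theta})$ becomes
equidistributed in $\T^n\times\T$. So the law of $D\Psi'$ tends to that of
$D\Psi\,(I+h_l\cos\vartheta_l\,\bar a_i\kappa_i^T)$, with $\vartheta_l$
independent of $\theta$. Choosing $K$ large enough for each member $\Psi$ of
the old sequence, we obtain the new one. This proves the claim.

By \eqref{cost}, \eqref{prob2} and \eqref{claim} with $l=3T$, we can now fix
$T$ and a volume preserving $\Psi$ such that $\|\Psi_*N-N\|_{r,p,q}\le\rho$,
and both sets $\Omega_i(\Psi,\rho)$ have measure greater than $\mu$.

\medskip\noindent\emph{Trapping orbits.}
We apply Lemma~\ref{move} a last time, with $t_1=2\sigma_2$ and
$t_2=2\sigma_1$, and define $P$ by
\[
  N+P=\Xi_*(N+G),\qquad \Xi=\Psi\circ\Theta .
\]
This perturbation is smooth and divergence free. For both values of $p$ we
have $\rho^{r+1}\mu^{1/p-1}\le C\rho^{r-1}$. So for large $K$,
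\[
  \|P\|_{r,p,q}\le\rho+C\rho^{r-1},
\]
which is arbitrarily small with $\rho$. As $\Xi$ preserves volume and $N+G$ is
divergence free, an integration by parts gives
\[
  [N+P]=[D\Xi\,(N+G)]=[N+G]=\om .
\]

Suppose that KAM applies to $P$, with modifying term $Y$. The flow $\phi^t$ of
$N+P-Y$ preserves volume, so its lift satisfies $[\phi^t-\id]=t(\om-Y)$. The
conjugacy keeps $\phi^t-\id-t\om$ bounded. Hence $Y=0$, and all orbits of
$N+P$ are dense. The same is then true for $N+G$.

But under $N+G$ the angles $z_i=\ip{k_i,\theta}$ obey the closed system
\[
  K^\tau\dot z_1=K^\tau\ip{k_1,\om}+2\sigma_1\cos z_2,\qquad
  K^\tau\dot z_2=K^\tau\ip{k_2,\om}+2\sigma_2\cos z_1 .
\]
Since $K^\tau\ip{k_i,\om}\to\sigma_i\ne0$, it has an equilibrium for large
$K$. As $k_1$ and $k_2$ are independent, the preimage of this equilibrium is a
nonempty, closed, invariant submanifold of $\T^n$ of codimension two. This
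contradiction proves the Converse Theorem.


\end{document}
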